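\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathrm F}
\newcommand{\CS}{\mathcal S}
\newcommand{\CO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\oZ}{\operatorname{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\abs}[1]{\lvert#1\rvert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{rmks}{Remarks}

\begin{document}

\title[Automatic extensions and the strong monodromy conjecture]{The strong monodromy conjecture for hypersurfaces with first-order annihilators}
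\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the poles of Igusa zeta integrals are constrained by logarithmic vector fields. As a consequence, the strong monodromy conjecture holds, in every dimension and over every $p$-adic field, whenever the annihilator of $f^s$ is generated by operators of order one. This settles the conjecture for locally quasi-homogeneous free divisors, and for locally quasi-homogeneous hypersurfaces whose singular locus has dimension at most one. A variant settles it for all semi-invariants of Dynkin quivers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\F$ be a finite extension of $\Q_p$, with a uniformizer $\varpi$ and with $\abs{\varpi}=q^{-1}$, where $q$ is the cardinality of the residue field. For an open subset $U$ of $\F^n$, write $\CS(U)$ for the space of Bruhat--Schwartz functions on $U$. Let $f_1,\dots,f_r\in\F[x]=\F[x_1,\dots,x_n]$ be non-constant polynomials, and put $f:=f_1\cdots f_r$. For a tuple $\omega=(\omega_1,\dots,\omega_r)$ of continuous characters $\F^\times\to\C^\times$, define its real part $\sigma\in\R^r$ by $\abs{\omega_i}=\abs{\,\cdot\,}^{\sigma_i}$. The Igusa zeta integral
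\[
 \oZ(\phi,\omega):=\int_{\F^n}\phi(x)\prod_{i=1}^r\omega_i(f_i(x))\,dx,\qquad \phi\in\CS(\F^n),
\]
converges when all $\sigma_i$ are positive. By Igusa \cite{Ig2} and Loeser \cite{Lo2}, $\oZ(\phi,\omega\abs{\,\cdot\,}^s)$ is a rational function of $q^{-s_1},\dots,q^{-s_r}$. Moreover, the real parts of the poles of $\oZ(\phi,\cdot)$ form a finite union of hyperplanes
\[
 \nu+N\cdot\sigma=0\qquad(\nu\in\Z_{>0},\ N\in\N^r\setminus\{0\}).
\]
A hyperplane which occurs for some $\phi$ will be called a \emph{polar hyperplane}. A resolution of singularities supplies a list of candidates, and the general question is which of them occur.

Let $D$ be the Weyl algebra of $\F^n$. Let $\Ann f^s\subset D[s]=D[s_1,\dots,s_r]$ be the annihilator of the symbol $f^s:=f_1^{s_1}\cdots f_r^{s_r}$. The Bernstein--Sato ideal is
\[
 B:=\F[s]\cap(\Ann f^s+D[s]f).
\]
When $r=1$, it is generated by the Bernstein--Sato polynomial $b_f$. The \emph{strong monodromy conjecture} predicts that
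\begin{equation}\label{smc}
 \text{every element of $B$ vanishes on every polar hyperplane.}
\end{equation}
This makes sense because polar hyperplanes are defined over $\Q$. The conjecture is due to Igusa when $r=1$ (see \cite{De}). See \cite{DL} for its topological version and \cite{Bu} for several polynomials. It is usually posed for almost all completions of a number field. We will not need to exclude any prime.

Our approach uses the infinitesimal symmetries of the $f_i$. Let $\Theta$ be the module of \emph{logarithmic} vector fields, that is, of polynomial vector fields $\theta$ such that
\[
 \theta f_i=\alpha_i(\theta)f_i\quad\text{with }\alpha_i(\theta)\in\F[x]\qquad(1\le i\le r).
\]
For $y\in\F^n$, put $L_y:=\{\theta(y)\mid\theta\in\Theta\}$, and call $\dim L_y$ the \emph{rank} of $y$. If $\theta\in\Theta$ vanishes at $y$, then its linear part $d\theta(y)$ preserves $L_y$, because $\Theta$ is a Lie algebra. Write $\tau_y(\theta)$ for the trace of $d\theta(y)$ on $\F^n/L_y$.

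\begin{dfn}\label{adm}
Let $\sigma\in\Q^r$. A point $y\in\F^n$ is \emph{$\sigma$-admissible} if $f(y)=0$ and
\[
 \tau_y(\theta)+\sum_{i=1}^r\sigma_i\,\alpha_i(\theta)(y)=0\qquad\text{for all $\theta\in\Theta$ with $\theta(y)=0$.}
\]
\end{dfn}

The operators
\begin{equation}\label{first}
 \theta-\sum_{i=1}^r s_i\,\alpha_i(\theta)\qquad(\theta\in\Theta)
\end{equation}
annihilate $f^s$. Let $I^{\log}\subset\Ann f^s$ be the left ideal which they generate, and put
\[
 B^{\log}:=\F[s]\cap(I^{\log}+D[s]f)\ \subset\ B.
\]
Our first theorem makes no assumption on the polynomials.

\begin{thm}\label{main1}
Let $H$ be a polar hyperplane. Then there is a point $y\in\F^n$ which is $\sigma$-admissible for all $\sigma\in H\cap\Q^r$. Moreover, every element of $B^{\log}$ vanishes on $H$.
\end{thm}

For example, let $r=1$ and $f=x_1^2-x_2^2x_3$. Blowing up the origin produces the candidate pole $-3/2$. The origin has rank $0$, and the fields $x_1\partial_1+x_2\partial_2$ and $x_1\partial_1+2x_3\partial_3$ impose the incompatible conditions $2+2\sigma=0$ and $3+2\sigma=0$. Away from the origin the hypersurface has normal crossings, and only $\sigma=-1$ can occur. Hence all poles have real part $-1$.

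The mechanism is visible in Tate's local theory. For $f=x$ and $g(x)=\varpi x$, a change of variable gives
\[
 \bigl(1-q\,\omega(\varpi)^{-1}\bigr)\oZ(\phi,\omega)=\oZ(\phi-\phi\circ g,\omega),
\]
and the right hand side is entire. Hong and Sun \cite[Theorem 1.4]{HS} established a general principle of this kind for actions of algebraic groups. Semi-invariant distributions, and generalized ones such as Laurent coefficients of zeta integrals, extend automatically and uniquely across any family of orbits that are not weakly admissible. Theorem \ref{main1} carries their idea over to an arbitrary hypersurface, on which no algebraic group need act. Combining it with a delta function argument, we obtain our second theorem.

\begin{thm}\label{main2}
Assume that $\Ann f^s$ is generated by the first-order operators \eqref{first}. Then the strong monodromy conjecture \eqref{smc} holds.
\end{thm}

The ideals $\Ann f^s$, $I^{\log}$, $B$ and $B^{\log}$ commute with extensions of the base field. Geometric hypotheses will refer to the complex polynomials obtained from any one field embedding $\F\to\C$.

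\begin{cor}\label{classes}
The assertion \eqref{smc} holds in each of the following cases.
\begin{itemize}
\item[(a)] $r=1$, and the ideal $(f,\partial_1f,\dots,\partial_nf)$ is of linear type.
\item[(b)] $f$ is tame, Saito-holonomic and strongly Euler-homogeneous.
\item[(c)] The reduced hypersurface $\{f=0\}$ is locally quasi-homogeneous, and either it is free, or its singular locus has dimension at most one.
\end{itemize}
\end{cor}

In the presence of a reductive group, we do not need to know the annihilator.

\begin{thm}\label{main3}
Let $f_1,\dots,f_r$ be semi-invariant polynomials on a representation $V$ of a reductive group $G$. Assume that every homogeneous $G$-invariant polynomial of positive degree on $V\times V^*$ lies in the ideal generated by the components of the moment map. Then \eqref{smc} holds. In particular, it holds for all semi-invariants of a Dynkin quiver, with any orientation and any dimension vector.
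\end{thm}

\begin{rmks}
(a) The terms in Corollary \ref{classes} are recalled in Section \ref{secann}. The polynomial $f$ need not be reduced. Case (c) includes discriminants of Coxeter groups and of stable maps in Mather's nice dimensions (see \cite{CNM}). It also includes the cone over any projective hypersurface with isolated quasi-homogeneous singularities.

(b) Theorem \ref{main3} also applies to the prehomogeneous spaces attached to graded orthogonal and symplectic Lie algebras; see Lemma \ref{graded}.

(c) Theorem \ref{main2}, Corollary \ref{classes} and Theorem \ref{main3} remain true for topological zeta functions; see Theorem \ref{top}. A bound for the orders of the poles is given in Proposition \ref{order}.

(d) We do not prove the conjecture for arbitrary polynomials, for which $B^{\log}$ may be zero. Nor do we treat motivic zeta functions.
\end{rmks}

Let us compare these results with earlier work. The conjecture is known for plane curves \cite{Lo1,Ta}, for certain Newton non-degenerate polynomials \cite{Lo3}, and for semi-quasihomogeneous singularities \cite{BBV}. For prehomogeneous vector spaces, the link between poles and semi-invariant measures on singular orbits goes back to Igusa \cite{Ig1}. Kimura, Sato and Zhu \cite{KSZ} used it to prove the conjecture for the irreducible reduced regular spaces. These two papers are the closest antecedents of Theorem \ref{main1}.

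The hypothesis of Theorem \ref{main2} was verified for locally quasi-homogeneous free divisors by Calder\'on-Moreno and Narv\'aez-Macarro \cite{CN}, and for the class (b) by Walther \cite{Wa} and Bath \cite{Ba}. Walther and Bath deduced the conjecture for tame hyperplane arrangements, where an explicit resolution controls the poles \cite{BMT}. All hyperplane arrangements have since been treated by Wu \cite{Wu} and by Davis and Yang \cite{DY}; our results do not include the non-tame ones. The cones in Remark (a) are studied by Bath and Veys \cite{BV}, who prove the conjecture for them in three variables, and by M.~Saito \cite{SaM}. What is new here is the control of the poles in all dimensions, without any knowledge of a resolution.

The main difficulty is that a vector field over $\F$ has a flow only for small times. Such a flow preserves $\abs{f_i}$ and the Haar measure, so it says nothing about the real part of a pole. In Section \ref{secsym} we build from a logarithmic vector field a formal symmetry which scales by powers of $\varpi$, and we make it convergent by Artin approximation. It fixes every nearby point of the same rank. This property takes the place of the localization principle of \cite{HS}, and yields the automatic extension theorem of Section \ref{secaut}. Theorems \ref{main1} and \ref{main2} are proved in Section \ref{secbs}, Corollary \ref{classes} in Section \ref{secann}, and Theorem \ref{main3} in Section \ref{secred}. Section \ref{secex} works out the example of the discriminant of a polynomial.

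\section{Logarithmic vector fields and local symmetries}\label{secsym}

\subsection{The local product structure}
Fix a point $y\in\F^n$ of rank $k$, and put $m:=n-k$. Let $\CO$ be the ring of convergent power series at $y$. An analytic germ of vector field $\theta$ is called logarithmic if $\theta f_i\in f_i\CO$ for all $i$.

The module $\Theta$ is the kernel of a linear map $\F[x]^n\to\bigoplus_i\F[x]/(f_i)$, and $\CO$ is flat over $\F[x]$. Hence the logarithmic germs are the $\CO$-linear combinations of elements of $\Theta$. Truncating the coefficients, we see that each logarithmic germ has the same $1$-jet at $y$, and the same numbers $\alpha_i(\theta)(y)$, as some element of $\Theta$. Thus rank and admissibility may be tested with germs. Both notions are also insensitive to extensions of the base field.

The following lemma is due to K.~Saito \cite[\S3]{SaK} over $\C$. The proof is the same over $\C$ and over $\F$.

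\begin{lem}\label{product}
There are analytic coordinates $(t,v)=(t_1,\dots,t_k,v_1,\dots,v_m)$ centered at $y$ such that
\[
 f_i=e_i(t,v)\,h_i(v),\qquad e_i(0,0)=1\qquad(1\le i\le r).
\]
Let $\Theta'$ be the module of germs of vector fields in the variables $v$ which are logarithmic for $h_1,\dots,h_r$. Then all elements of $\Theta'$ vanish at $0$, and every logarithmic germ at $y$ has the form
\begin{equation}\label{expand}
 \theta=\sum_{j=1}^k a_j\,\partial_{t_j}+\sum_{\beta\in\N^k}t^\beta\eta_\beta\qquad(a_j\in\CO,\ \eta_\beta\in\Theta').
\end{equation}
\end{lem}

\begin{proof}
Suppose that some logarithmic germ does not vanish at $y$. By the existence theorem for analytic differential equations in characteristic zero (see \cite[Part II, Chapter V]{Se}), it equals $\partial_{t_1}$ in suitable coordinates. The equation $\partial_{t_1}f_i=\alpha_if_i$ gives
\[
 f_i=\exp\Bigl(\int_0^{t_1}\alpha_i\,dt_1\Bigr)\cdot f_i|_{t_1=0}.
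\]
Repeat this with the restrictions $f_i|_{t_1=0}$, until all logarithmic germs in the remaining variables $v$ vanish at the origin.

Being logarithmic depends only on the ideals $f_i\CO=h_i\CO$. Expanding the condition $\theta h_i\in h_i\CO$ in powers of $t$ gives \eqref{expand}. In particular $L_y$ is spanned by the $\partial_{t_j}$, so there are $k$ of them.
\end{proof}

For $\eta\in\Theta'$, write $\eta h_i=\alpha_i'(\eta)h_i$. For $\theta$ as in \eqref{expand}, we have
\begin{equation}\label{alpha}
 \alpha_i(\theta)=\frac{\theta e_i}{e_i}+\sum_\beta t^\beta\alpha_i'(\eta_\beta).
\end{equation}
If $\theta(y)=0$, then $\tau_y(\theta)=\tr d\eta_0(0)$ and $\alpha_i(\theta)(y)=\alpha_i'(\eta_0)(0)$. Each element of $\Theta'$ is itself a logarithmic germ vanishing at $y$. So when $f(y)=0$, the point $y$ is $\sigma$-admissible if and only if
\begin{equation}\label{adm2}
 \tr d\eta(0)+\sum_i\sigma_i\,\alpha_i'(\eta)(0)=0\qquad\text{for all }\eta\in\Theta'.
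\end{equation}

Let $\fa$ be the ideal of the convergent power series ring $\F\{v\}$ generated by the coefficients of all elements of $\Theta'$. It is finitely generated, and its elements vanish at $0$.

\begin{lem}\label{vanish}
Each element of $\fa$ vanishes at all points of rank $k$ sufficiently close to $y$.
\end{lem}

\begin{proof}
Let $\eta\in\Theta'$. The fields $\partial_{t_1},\dots,\partial_{t_k}$ and $\eta$ are logarithmic at all points near $y$. Where $\eta$ does not vanish, they are linearly independent and the rank exceeds $k$.
\end{proof}

\subsection{Scaling symmetries}
We use Artin's approximation theorem \cite[Theorem 1.2]{Ar} in the following form. If a finite system of convergent equations $\Phi(v,w)=0$ over $\F$ has a formal solution $w(v)$ with $w(0)=0$, then it has a convergent solution with $w(0)=0$.

\begin{lem}\label{scale}
Let $\eta\in\Theta'$. Let $\rho:\bar\F\to\Q$ be a Galois invariant $\Q$-linear map which takes integer values on the eigenvalues of $d\eta(0)$. Then there are a germ $\gamma$ of analytic automorphism of $(\F^m,0)$ and units $u_i\in\F\{v\}$ such that
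\[
 \gamma(v)\equiv v\pmod{\fa},\qquad h_i\circ\gamma=u_ih_i,
\]
and
\[
 u_i(0)=\varpi^{\rho(\alpha_i'(\eta)(0))},\qquad \det d\gamma(0)=\varpi^{\rho(\tr d\eta(0))}.
\]
\end{lem}

\begin{proof}
Let $\fm$ be the maximal ideal of $\F[[v]]$. Since $\eta$ vanishes at $0$, it acts as a derivation on each finite dimensional algebra $R_N:=\bar\F\otimes_\F\F[[v]]/\fm^N$. Its eigenvalues there are sums of eigenvalues of $d\eta(0)$, so $\rho$ is integral on them.

Let $\gamma_N$ act by the scalar $\varpi^{\rho(\lambda)}$ on the generalized $\lambda$-eigenspace of $\eta$ in $R_N$. The product of the generalized eigenspaces for $\lambda$ and $\lambda'$ lies in the one for $\lambda+\lambda'$. Hence $\gamma_N$ is an algebra automorphism. It commutes with the Galois action, so it is defined over $\F$. The $\gamma_N$ are compatible, and define an automorphism $\hat\gamma$ of $\F[[v]]$. Its determinant on $\fm/\fm^2$ is $\varpi^{\rho(\tr d\eta(0))}$.

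By the Chinese remainder theorem, $\gamma_N=P_N(\eta)$ for a polynomial $P_N$. Applying both sides to $1$ shows that $P_N(0)=1$. Since all ideals of $\F[[v]]$ are $\fm$-adically closed, this has two consequences.

First, $\hat\gamma$ preserves the $\eta$-stable ideal $(h_i)$. The line $(h_i)/\fm(h_i)$ is a subquotient of $\F[[v]]/\fm^N$ for large $N$, and $\eta$ acts on it by $\alpha_i'(\eta)(0)$. Thus $\hat\gamma(h_i)=\hat u_ih_i$ with $\hat u_i(0)=\varpi^{\rho(\alpha_i'(\eta)(0))}$.

Second, the image of $\eta$ lies in $\fa\F[[v]]$, and therefore so does the image of $\hat\gamma-1$. Let $z_1,\dots,z_l$ generate $\fa$. We may write $\hat\gamma(v)=v+\sum_j z_j(v)\hat w_j(v)$ with $\hat w_j\in\F[[v]]^m$.

We have found a formal solution $(\hat w_j,\hat u_i)$ of the system
\[
 h_i\Bigl(v+\sum_{j=1}^l z_j(v)\,w_j\Bigr)=u_i\,h_i(v)\qquad(1\le i\le r).
\]
As $z_j(0)=0$, these equations are convergent in $v$, $w_j-\hat w_j(0)$ and $u_i-\hat u_i(0)$. Artin's theorem gives a convergent solution $(w_j,u_i)$ with the same constant terms. Put $\gamma(v):=v+\sum_jz_j(v)w_j(v)$. Its linear part depends only on the $w_j(0)$, so it is that of $\hat\gamma(v)$. In particular $\gamma$ is invertible, and it has all the required properties.
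\end{proof}

\subsection{The inertia group}
Let $G_y$ be the group of germs $g$ of analytic automorphisms of $(\F^n,y)$ such that
\begin{itemize}
\item $f_i\circ g=u_{i,g}f_i$ for some units $u_{i,g}\in\CO$; and
\item $g$ fixes every point of rank $k$ sufficiently close to $y$.
\end{itemize}
Put
\[
 A_y:=\Bigl\{\sigma\in\R^r\ \Big|\ \abs{\det dg(y)}\prod_i\abs{u_{i,g}(y)}^{\sigma_i}=1\text{ for all }g\in G_y\Bigr\}.
\]
This is a possibly empty affine subspace of $\R^r$, defined by equations with integer coefficients.

\begin{prp}\label{inertia}
Assume that $f(y)=0$. If $\sigma\in A_y\cap\Q^r$, then $y$ is $\sigma$-admissible.
\end{prp}

\begin{proof}
Suppose that for some $\eta\in\Theta'$ the left hand side of \eqref{adm2} is a non-zero element $c\in\F$. Choose a $\Q$-linear map $\F\to\Q$ which does not kill $c$. Compose it with the normalized trace $\bar\F\to\F$, and multiply by a suitable positive integer. We get a map $\rho$ as in Lemma \ref{scale}, with $\rho(c)\neq0$.

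Let $\gamma$ and $u_i$ be given by that lemma, and put $g(t,v):=(t,\gamma(v))$. Then $f_i\circ g=(e_i\circ g)e_i^{-1}u_i\,f_i$. Together with Lemma \ref{vanish}, this shows that $g\in G_y$ and $u_{i,g}(y)=u_i(0)$. Since $\sigma$ is rational,
\[
 \abs{\det dg(y)}\prod_i\abs{u_{i,g}(y)}^{\sigma_i}=q^{-\rho(c)}\neq1.
\]
This contradicts $\sigma\in A_y$.
\end{proof}

\section{Automatic extensions of zeta integrals}\label{secaut}

\subsection{Semi-invariance}
Let $U_k$ be the set of points of $\F^n$ of rank at least $k$. These sets are open, and
\[
 \{f\neq0\}=U_n\subset U_{n-1}\subset\dots\subset U_0=\F^n.
\]
For the first equality, note that $f\partial_j\in\Theta$ for all $j$, and that the $f_i$ are units at a point of rank $n$ by Lemma \ref{product}.

Fix a tuple of characters $\omega^0$, and let $\omega$ range over the tuples $\omega^0\abs{\,\cdot\,}^s$ with $s\in\C^r$. For $g\in G_y$, put
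\[
 c_g(\omega):=\abs{\det dg(y)}\prod_i\omega_i(u_{i,g}(y)).
\]

\begin{lem}\label{recursion}
Let $y$ be a point of rank $k<n$, and let $g\in G_y$. Then $y$ has an open neighborhood $W_0$ such that for all $\phi\in\CS(W_0)$, the function $\phi-\phi\circ g$ belongs to $\CS(U_{k+1})$, and
\begin{equation}\label{rec}
 \bigl(1-c_g(\omega)^{-1}\bigr)\oZ(\phi,\omega)=\oZ(\phi-\phi\circ g,\omega).
\end{equation}
\end{lem}

\begin{proof}
Represent $g$ by an analytic isomorphism $W\to g(W)$, where $W\subset U_k$ is an open neighborhood of $y$. Shrink $W$ so that $g$ fixes all its points of rank $k$, and so that $\abs{\det dg}$, $\abs{u_{i,g}}$ and $\omega_i^0\circ u_{i,g}$ are constant on it. Put $W_0:=W\cap g(W)$.

For $\phi\in\CS(W_0)$, both $\phi$ and $\phi\circ g$ belong to $\CS(W)$, and they agree at the points of rank $k$. The support of a Bruhat--Schwartz function is the set where it is non-zero. Hence $\phi-\phi\circ g\in\CS(U_{k+1})$.

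The change of variables $x\mapsto g(x)$ gives
\begin{equation}\label{semi}
 \oZ(\phi,\omega)=c_g(\omega)\oZ(\phi\circ g,\omega),
\end{equation}
first in the domain of convergence, and then everywhere by continuation. This implies \eqref{rec}.
\end{proof}

\subsection{Extension across a non-admissible stratum}
When $r=1$, the identity \eqref{semi} says that the Laurent coefficients of $\oZ$ at $\omega^0$ are generalized semi-invariant under local symmetries, in the sense of \cite{HS}. If $c_g(\omega^0)\ne1$, then \eqref{rec} recovers them near $y$ from their restrictions to $U_{k+1}$. The next theorem makes this precise.

\begin{thm}\label{auto}
Let $\sigma$ be the real part of $\omega^0$, and let $0\le k<n$. Assume that $\sigma\notin A_y$ for all points $y$ of rank $k$. Then for each $\phi\in\CS(U_k)$, the function $\oZ(\phi,\cdot)$ is a finite sum
\[
 \sum_j a_j(\cdot)\oZ(\phi_j,\cdot),
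\]
where $\phi_j\in\CS(U_{k+1})$ and $a_j$ is holomorphic at $\omega^0$.
\end{thm}

\begin{proof}
For each $y$ of rank $k$, choose $g\in G_y$ with $\abs{c_g(\omega^0)}\neq1$, and a neighborhood $W_0$ as in Lemma \ref{recursion}. These neighborhoods and $U_{k+1}$ cover $U_k$. Write $\phi$ as a finite sum of functions supported in members of this cover, and apply \eqref{rec}.
\end{proof}

\begin{cor}\label{poles}
The real part of every pole of $\oZ(\phi,\cdot)$, where $\phi\in\CS(\F^n)$, belongs to $A_y$ for some $y\in\F^n$ with $f(y)=0$.
\end{cor}

\begin{proof}
If $\phi\in\CS(U_n)$, then $\oZ(\phi,\cdot)$ is entire. Apply Theorem \ref{auto} for $k=n-1,\dots,0$.
\end{proof}

\section{Admissible points and Bernstein--Sato ideals}\label{secbs}

\subsection{A delta function solution}
Testing an annihilator against a delta function is a known way of producing roots; it is used for arrangements in \cite{Wa,Ba}. We need the following version.

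\begin{prp}\label{delta}
Let $\sigma\in\Q^r$. If some point is $\sigma$-admissible, then $b(\sigma)=0$ for all $b\in B^{\log}$.
\end{prp}

\begin{proof}
Let $y$ be $\sigma$-admissible, and use the notation of Lemma \ref{product}. Let $\hat D\supset D$ be the ring of differential operators with coefficients in $\F[[t,v]]$. The module
\[
 \Delta:=\hat D\Big/\Bigl(\sum_j\hat D\,\partial_{t_j}+\sum_j\hat D\,v_j\Bigr)\cong\F[[t]][\partial_{v_1},\dots,\partial_{v_m}]
\]
is non-zero. Let $\delta$ be the class of $1$. Define $e^\sigma:=\prod_ie_i^{\sigma_i}$ by the binomial series, and put $\delta':=e^\sigma\delta\neq0$.

Since $f(y)=0$, some $h_i$ vanishes at $0$, and so $f\delta'=0$. If $a\in\F[[t,v]]$ vanishes on $v=0$, then
\[
 a\,\partial_{v_j}\delta=-\frac{\partial a}{\partial v_j}(t,0)\,\delta.
\]
Let $\theta\in\Theta$, expanded as in \eqref{expand}. All the $\eta_\beta$ vanish at $0$, so \eqref{alpha} gives
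\[
 \Bigl(\theta-\sum_i\sigma_i\alpha_i(\theta)\Bigr)\delta'
 =-e^\sigma\sum_\beta t^\beta\Bigl(\tr d\eta_\beta(0)+\sum_i\sigma_i\,\alpha_i'(\eta_\beta)(0)\Bigr)\delta .
\]
This is zero by \eqref{adm2}.

Now let $s_i$ act on $\Delta$ by $\sigma_i$. We have shown that the left ideal $I^{\log}+D[s]f$ kills $\delta'$. Hence $b(\sigma)\delta'=0$ for all $b\in B^{\log}$.
\end{proof}

\subsection{Proofs of Theorems \ref{main1} and \ref{main2}}
Let $H$ be a polar hyperplane. By Corollary \ref{poles}, it is covered by the sets $A_y$ with $f(y)=0$. There are only countably many rational affine subspaces of $\R^r$, and $H$ is not a countable union of proper affine subspaces. Hence $H\subset A_y$ for a single $y$.

By Proposition \ref{inertia}, this point is $\sigma$-admissible for all $\sigma\in H\cap\Q^r$. By Proposition \ref{delta}, every element of $B^{\log}$ vanishes on $H\cap\Q^r$, which is Zariski dense in $H$. This proves Theorem \ref{main1}.

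If $\Ann f^s=I^{\log}$, then $B=B^{\log}$, and Theorem \ref{main2} follows. \qed

\subsection{The order of a pole}

\begin{prp}\label{order}
Assume that $r=1$ and $B^{\log}\neq0$. Then the order of a pole with real part $\sigma$ is at most the number of distinct ranks of $\sigma$-admissible points.
\end{prp}

\begin{proof}
Let $\omega^0$ be the pole. Let $o_k$ be the supremum of the pole orders at $\omega^0$ of the functions $\oZ(\phi,\cdot)$ with $\phi\in\CS(U_k)$. Then $o_n=0$. If no point of rank $k<n$ is $\sigma$-admissible, then $o_k\le o_{k+1}$ by Proposition \ref{inertia} and Theorem \ref{auto}. It remains to check that $o_k\le o_{k+1}+1$ in all cases.

Let $y$ have rank $k<n$. Since $B^{\log}\ne0$, Propositions \ref{inertia} and \ref{delta} show that $A_y\neq\R$. So there is $g\in G_y$ for which
\[
 1-c_g(\omega^0\abs{\,\cdot\,}^s)^{-1}=1-c_g(\omega^0)^{-1}\abs{u_{1,g}(y)}^{-s}
\]
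is not identically zero. This function has at most a simple zero at $s=0$. We conclude by \eqref{rec}, as in the proof of Theorem \ref{auto}.
\end{proof}

\subsection{A variant for topological zeta functions}
In this subsection the $f_i$ have complex coefficients, and $x\in\C^n$ is a zero of $f$. Let $\pi:Y\to\C^n$ be a log resolution of $f$, and let $E_j$ ($j\in J$) be the components of the divisor of $f\circ\pi$. Let $N_j\in\N^r$ be the vector of multiplicities of the $f_i\circ\pi$ along $E_j$, and let $\nu_j-1$ be the multiplicity of the Jacobian of $\pi$. The topological zeta function is
\[
 \oZ_{\mathrm{top},x}(s):=\sum_{I\subset J}\chi\bigl(E_I^\circ\cap\pi^{-1}(x)\bigr)\prod_{j\in I}\frac1{\nu_j+N_j\cdot s},
\]
where $E_I^\circ$ is the set of points which lie on $E_j$ exactly when $j\in I$.

We recall a theorem of Denef and Loeser \cite[Th\'eor\`eme 2.2]{DL}. Suppose that $r=1$, and that $f$ and $x$ are defined over a number field $K$. Then each pole of $\oZ_{\mathrm{top},x}$ is a pole of $s\mapsto\oZ(\phi,\abs{\,\cdot\,}^s)$ for some $p$-adic field $\F\supset K$, where $\phi$ is the characteristic function of the residue class of $x$.

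\begin{thm}\label{top}
Every element of $B^{\log}\subset\C[s]$ vanishes on the polar locus of $\oZ_{\mathrm{top},x}$.
\end{thm}

\begin{proof}
Suppose that $b\in B^{\log}$ does not vanish on a component $H=\{\nu+N\cdot s=0\}$ of the polar locus. The membership $b\in B^{\log}$ is expressed by finitely many identities in $\C[x]$ and $D[s]$. These identities, the point $x$, the resolution and its strata are defined over a finitely generated $\Q$-subalgebra of $\C$. Specialization at a general closed point preserves the numbers $N_j$ and $\nu_j$, the Euler characteristics, and the condition $b|_H\neq0$. So we may assume that all the data are defined over a number field.

For $a\in\Z_{>0}^r$, put $z_a:=-\nu/(N\cdot a)$. The points $z_aa$ are Zariski dense in $H$. Choose $a$ such that $b(z_aa)\neq0$ and such that $z\mapsto\oZ_{\mathrm{top},x}(za)$ has a pole at $z_a$. The latter function is the topological zeta function of $f_1^{a_1}\cdots f_r^{a_r}$.

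By the theorem of Denef and Loeser, $z\mapsto\oZ(\phi,\abs{\,\cdot\,}^{za})$ has a pole at $z_a$ for some $\F$ and $\phi$. Thus $z_aa$ is the real part of a pole of $\oZ(\phi,\cdot)$. Corollary \ref{poles} and Propositions \ref{inertia} and \ref{delta} give $b(z_aa)=0$, a contradiction.
\end{proof}

Under the hypotheses of Theorem \ref{main2}, Corollary \ref{classes} or Theorem \ref{main3}, what we prove is that $B=B^{\log}$. So the topological strong monodromy conjecture holds in all these cases.

\section{Hypersurfaces with first-order annihilators}\label{secann}

This section proves Corollary \ref{classes}. We work over $\C$, and check in each case that $\Ann f^s=I^{\log}$.

\subsection{Jacobian ideals of linear type}
In case (a), the hypothesis means that the homogeneous polynomials $R\in\C[x][s,\xi_1,\dots,\xi_n]$ with $R(f,\partial_1f,\dots,\partial_nf)=0$ lie in the ideal generated by the linear ones. The following argument is standard (cf.\ \cite{CN}).

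Give $s$ and the $\partial_j$ order one. Let $P\in\Ann f^s$ have order $d$. The coefficient of $s^d$ in $(Pf^s)/f^s$ is the value of the symbol of $P$ at $(s,\xi)=(1,df/f)$. Hence this symbol is a relation $R$ as above. The linear relations are the symbols of the operators \eqref{first}. So $P$ is congruent modulo $I^{\log}$ to an annihilator of smaller order, and $P\in I^{\log}$ by induction.

\subsection{The theorem of Walther and Bath}
Let $X\subset\C^n$ be the reduced hypersurface $\{f=0\}$. One says that $f$ is
\begin{itemize}
\item \emph{tame} if the stalks of $\Omega^j(\log X)$ have projective dimension at most $j$, for all $j$;
\item \emph{Saito-holonomic} if the partition of $\C^n$ into the leaves of $\Theta$ is locally finite;
\item \emph{strongly Euler-homogeneous} if at each $y\in X$ there is a germ of vector field $\theta$ with $\theta(y)=0$ and $\theta f=f$.
\end{itemize}

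\begin{thm}[{\cite[Theorem 3.26]{Wa}, \cite[Theorem 2.29]{Ba}}]\label{wb}
If $f=f_1\cdots f_r$ has these three properties, then at each point the annihilator of $f^s$ in the ring of analytic differential operators, with $s_1,\dots,s_r$ adjoined, is generated by the operators \eqref{first} attached to logarithmic germs.
\end{thm}

Analytic local rings are faithfully flat over algebraic ones. Hence $\Ann f^s/I^{\log}$ has zero localization at every closed point, and so it is zero. This settles case (b).

\subsection{Locally quasi-homogeneous hypersurfaces}
The hypersurface $X$ is \emph{free} if $\Theta$ is locally free. It is \emph{locally quasi-homogeneous} if near each of its points it is defined, in suitable analytic coordinates centered there, by a weighted homogeneous polynomial with positive weights. Case (c) follows from case (b) and the next lemma, which is standard.

\begin{lem}
Assume that $X$ is locally quasi-homogeneous. Then $f$ is strongly Euler-homogeneous and Saito-holonomic. If moreover $X$ is free, or its singular locus has dimension at most one, then $f$ is tame.
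\end{lem}

\begin{proof}
Let $y\in X$, and let $h$ be a reduced weighted homogeneous local equation. Let $E$ be the weighted Euler field, normalized by $Eh=h$. It is tangent to all components of $X$, so $Ef=\alpha f$ for some germ $\alpha$. The terms of lowest weight show that $\alpha(y)>0$. Thus $E/\alpha$ exhibits strong Euler-homogeneity.

Expand $E$ as in \eqref{expand}. The eigenvalues of $d\eta_0(0)$ are among those of $dE(y)$, so $\eta_0$ has an isolated zero. Hence the points near $y$ with the same rank $k$ as $y$ are those with $v=0$. So the locus of rank $k$ is a smooth algebraic variety of dimension $k$, and its finitely many components are leaves. Thus $f$ is Saito-holonomic.

If $X$ is free, then all $\Omega^j(\log X)$ are locally free. Assume instead that $n\geq2$ and that the singular locus has dimension at most one. Work with stalks at $y$, and let $Z^j$ be the kernel of $dh\wedge:\Omega^j\to\Omega^{j+1}$. Contraction with $E$ is a contracting homotopy of the complex $(\Omega^\bullet(\log X),\frac{dh}{h}\wedge)$, whose modules of cycles are the $h^{-1}Z^j$. Therefore
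\[
 \Omega^j(\log X)\cong Z^j\oplus Z^{j+1}.
\]
The partial derivatives of $h$ generate an ideal of grade at least $n-1$, so the Koszul complex $(\Omega^\bullet,dh\wedge)$ is exact in degrees at most $n-2$. Hence $Z^0=0$, and $Z^j$ has projective dimension at most $j-1$ for $1\le j\le n-2$. The module $Z^{n-1}$ is a second syzygy, so it has projective dimension at most $n-2$. Finally $Z^n$ is free. Thus $f$ is tame.
\end{proof}

\section{Semi-invariants of reductive groups}\label{secred}

We continue to work over $\C$. Let $G$ be a reductive group, possibly disconnected, acting linearly on $V$. For $\xi\in\Lie(G)$, let $\xi_V$ be the corresponding linear vector field, and let $\mu_\xi\in\C[V\times V^*]$ be its symbol. The hypothesis of Theorem \ref{main3} reads
\begin{equation}\label{hyp}
 \C[V\times V^*]^G_{>0}\subset\bigl(\mu_\xi\mid\xi\in\Lie(G)\bigr).
\end{equation}

\subsection{Invariant differential operators}

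\begin{prp}\label{invop}
If the $f_i$ are semi-invariant and \eqref{hyp} holds, then $B=B^{\log}$.
\end{prp}

\begin{proof}
The fields $\xi_V$ are logarithmic, and $\lambda_i(\xi):=\alpha_i(\xi_V)$ defines a $G$-invariant linear form on $\Lie(G)$. We claim that
\begin{equation}\label{scalar}
 D^G[s]\subset\C[s]+I^{\log}.
\end{equation}
Filter $D$ by the total degree in $x$ and $\partial$. Let $P\in D^G$ have degree $d>0$, and let $\{\xi_j\}$ be a basis of $\Lie(G)$. By \eqref{hyp}, the symbol of $P$ equals $\sum_ja_j\mu_{\xi_j}$, with $a_j$ homogeneous of degree $d-2$. Since $G$ is reductive, we may assume that $\sum_ja_j\otimes\xi_j$ is $G$-invariant. Let $P_j\in D$ be the image of $a_j$ under symmetrization, which is $G$-equivariant. Then
\[
 P-\sum_jP_j\Bigl((\xi_j)_V-\sum_is_i\lambda_i(\xi_j)\Bigr)
\]
is a polynomial in $s$ whose coefficients lie in $D^G$ and have degree less than $d$. The claim follows by induction.

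Now let $b\in B$, so that $Pf^s=b(s)f^s$ for some $P\in D[s]f$. The forms $df_i/f_i$ are $G$-invariant. Hence every $G$-translate of $P$ satisfies the same equation. The left ideal $D[s]f$ is $G$-stable, so after applying the Reynolds operator we may assume that $P\in D^G[s]$.

By \eqref{scalar}, $P\equiv b'(s)$ modulo $I^{\log}$ for some $b'\in\C[s]$. Applying both sides to $f^s$ gives $b'=b$. Therefore $b\in I^{\log}+D[s]f$.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
The first assertion follows from Proposition \ref{invop} and Theorem \ref{main1}.

Let $Q$ be a Dynkin quiver. Let $V$ be its space of representations of a given dimension vector, and let $G$ be the corresponding product of general linear groups. Then $V\times V^*$ is the space of representations of the double quiver. The ideal in \eqref{hyp} is generated by the matrix entries of $\sum_{a\in Q}[a,a^*]$.

By Le Bruyn and Procesi \cite{LP}, $\C[V\times V^*]^G$ is generated by the traces along oriented cycles of positive length. Modulo the ideal, such a trace depends only on the class of the cycle in $\Pi/[\Pi,\Pi]$, where $\Pi$ is the preprojective algebra of $Q$. For a Dynkin quiver in characteristic zero, $\Pi/[\Pi,\Pi]$ vanishes in positive degrees (see \cite{MOV,EE}). This proves \eqref{hyp}. \qed

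\subsection{Graded classical Lie algebras}
Let $\tilde G$ be the isometry group of a non-degenerate symmetric or alternating form on a finite dimensional space. Let $h\in\Lie(\tilde G)$ be semisimple, and let $G$ be its centralizer in $\tilde G$.

\begin{lem}\label{graded}
The representation $V=\{x\in\Lie(\tilde G)\mid[h,x]=x\}$ of $G$ satisfies \eqref{hyp}.
\end{lem}

\begin{proof}
The trace form identifies $V^*$ with $\{y\in\Lie(\tilde G)\mid[h,y]=-y\}$, and the moment map with $[x,y]$. The variety $\tilde G\times^G(V\times V^*)$ is closed in $\Lie(\tilde G)^3$ via $(g,x,y)\mapsto g.(x,y,h)$. So every $G$-invariant on $V\times V^*$ is the restriction of a $\tilde G$-invariant on $\Lie(\tilde G)^3$. By Procesi \cite{Pr}, it is a polynomial in the traces of words in $x$, $y$ and $h$.

It is therefore enough to consider $\tr(\epsilon_c\,w)$, where $w$ is a non-empty word in $x$ and $y$, and $\epsilon_c$ is the projection to the $c$-eigenspace of $h$. This trace is zero unless $x$ and $y$ occur the same number $j\ge1$ of times. In that case it is congruent to $T_c:=\tr(\epsilon_cx^jy^j)$ modulo the entries of $[x,y]$. Since $\epsilon_cx=x\epsilon_{c-1}$, we have
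\[
 T_c=\tr(\epsilon_{c-1}x^{j-1}y^jx)\equiv T_{c-1}.
\]
As $\epsilon_{c-l}=0$ for large $l$, it follows that $T_c\equiv0$.
\end{proof}

\section{The discriminant of a polynomial}\label{secex}

Let $r=1$ and $n\geq2$, and let $f$ be the discriminant of $T^n+x_1T^{n-1}+\dots+x_n$. It defines a locally quasi-homogeneous free divisor. By Opdam \cite{Op},
\[
 b_f(s)=\prod_{d=2}^n\prod_{j=1}^{d-1}\Bigl(s+\frac12+\frac jd\Bigr).
\]
The following proposition holds for every $\F$, including residue characteristics $p\le n$, where the roots may generate wildly ramified extensions.

\begin{prp}
Every pole of $\oZ(\phi,\cdot)$ has real part $-\frac12-\frac1l$ for some integer $2\le l\le n$. Its order is at most $\lfloor n/l\rfloor$, which is the multiplicity of $-\frac12-\frac1l$ as a root of $b_f$.
\end{prp}

\begin{proof}
Let $y$ be a $\sigma$-admissible point. After a finite extension of $\F$, we may assume that the corresponding polynomial splits, with $k$ distinct roots of multiplicities $l_1,\dots,l_k$. Nearby polynomials factor accordingly. Centering each factor, we get coordinates $(t_1,\dots,t_k,v^{(1)},\dots,v^{(k)})$ at $y$ in which $f$ is a unit times $\prod_j\Delta_{l_j}(v^{(j)})$. Here $\Delta_l$ is the discriminant of $T^l+v_2T^{l-2}+\dots+v_l$.

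The polynomial $\Delta_l$ is weighted homogeneous of degree $l(l-1)$ for the weights $2,\dots,l$, and it vanishes to order $l-1$ at the origin. Thus $f$ vanishes to order $n-k$ at $y$, and to smaller order at the nearby points with $v\ne0$. By Lemma \ref{product}, the rank of $y$ is therefore $k$.

If $l=l_j\ge2$, then the Euler field of the $j$-th factor gives
\[
 \frac{(l-1)(l+2)}2+\sigma\,l(l-1)=0,\qquad\text{that is,}\qquad\sigma=-\frac12-\frac1l.
\]
Hence all multiple roots have the same multiplicity $l$. If there are $a$ of them, then $1\le a\le\lfloor n/l\rfloor$ and $y$ has rank $n-a(l-1)$. Theorem \ref{main1} and Proposition \ref{order} now give the location and the order of the poles.

Finally, the pairs $(d,j)$ with $j/d=1/l$ in Opdam's formula correspond to the multiples $d$ of $l$ with $d\le n$. There are $\lfloor n/l\rfloor$ of them.
\end{proof}

\begin{thebibliography}{MOV}

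\bibitem[Ar]{Ar} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968).

\bibitem[Ba]{Ba} D. Bath, \emph{Bernstein--Sato varieties and annihilation of powers}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[BV]{BV} D. Bath and W. Veys, \emph{The strong monodromy conjecture for a class of homogeneous polynomials in three variables}, arXiv:2602.20922.

\bibitem[BBV]{BBV} G. Blanco, N. Budur and R. van der Veer, \emph{Monodromy conjecture for semi-quasihomogeneous hypersurfaces}, Math. Nachr. 296 (2023).

\bibitem[Bu]{Bu} N. Budur, \emph{Bernstein--Sato ideals and local systems}, Ann. Inst. Fourier 65 (2015).

\bibitem[BMT]{BMT} N. Budur, M. Musta\c t\u a and Z. Teitler, \emph{The monodromy conjecture for hyperplane arrangements}, Geom. Dedicata 153 (2011).

\bibitem[CN]{CN} F. Calder\'on-Moreno and L. Narv\'aez-Macarro, \emph{The module $\mathcal Df^s$ for locally quasi-homogeneous free divisors}, Compositio Math. 134 (2002).

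\bibitem[CNM]{CNM} F. Castro-Jim\'enez, L. Narv\'aez-Macarro and D. Mond, \emph{Cohomology of the complement of a free divisor}, Trans. Amer. Math. Soc. 348 (1996).

\bibitem[DY]{DY} D. Davis and R. Yang, \emph{Multivariate $V$-filtrations and the strong monodromy conjecture for hyperplane arrangements}, preprint, 2026.

\bibitem[De]{De} J. Denef, \emph{Report on Igusa's local zeta function}, S\'eminaire Bourbaki, Exp. 741, Ast\'erisque 201--203 (1991).

\bibitem[DL]{DL} J. Denef and F. Loeser, \emph{Caract\'eristiques d'Euler--Poincar\'e, fonctions z\^eta locales et modifications analytiques}, J. Amer. Math. Soc. 5 (1992).

\bibitem[EE]{EE} P. Etingof and C.-H. Eu, \emph{Hochschild and cyclic homology of preprojective algebras of ADE quivers}, Mosc. Math. J. 7 (2007).

\bibitem[HS]{HS} J. Hong and B. Sun, \emph{Generalized semi-invariant distributions on $p$-adic spaces}, Math. Ann. 367 (2017).

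\bibitem[Ig1]{Ig1} J.-I. Igusa, \emph{Some results on $p$-adic complex powers}, Amer. J. Math. 106 (1984).

\bibitem[Ig2]{Ig2} J.-I. Igusa, \emph{An introduction to the theory of local zeta functions}, AMS/IP Studies in Advanced Mathematics 14, 2000.

\bibitem[KSZ]{KSZ} T. Kimura, F. Sato and X.-W. Zhu, \emph{On the poles of $p$-adic complex powers and the $b$-functions of prehomogeneous vector spaces}, Amer. J. Math. 112 (1990).

\bibitem[LP]{LP} L. Le Bruyn and C. Procesi, \emph{Semisimple representations of quivers}, Trans. Amer. Math. Soc. 317 (1990).

\bibitem[Lo1]{Lo1} F. Loeser, \emph{Fonctions d'Igusa $p$-adiques et polyn\^omes de Bernstein}, Amer. J. Math. 110 (1988).

\bibitem[Lo2]{Lo2} F. Loeser, \emph{Fonctions z\^eta locales d'Igusa \`a plusieurs variables, int\'egration dans les fibres, et discriminants}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[Lo3]{Lo3} F. Loeser, \emph{Fonctions d'Igusa $p$-adiques, polyn\^omes de Bernstein, et poly\`edres de Newton}, J. Reine Angew. Math. 412 (1990).

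\bibitem[MOV]{MOV} A. Malkin, V. Ostrik and M. Vybornov, \emph{Quiver varieties and Lusztig's algebra}, Adv. Math. 203 (2006).

\bibitem[Op]{Op} E. Opdam, \emph{Some applications of hypergeometric shift operators}, Invent. Math. 98 (1989).

\bibitem[Pr]{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).

\bibitem[SaK]{SaK} K. Saito, \emph{Theory of logarithmic differential forms and logarithmic vector fields}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27 (1980).

\bibitem[SaM]{SaM} M. Saito, \emph{Strong monodromy conjecture for defining polynomials of projective hypersurfaces having only weighted homogeneous isolated singularities}, arXiv:2602.24153.

\bibitem[Se]{Se} J.-P. Serre, \emph{Lie algebras and Lie groups}, Lecture Notes in Mathematics 1500, Springer, 1992.

\bibitem[Ta]{Ta} S. Tan, \emph{The multivariable strong monodromy conjecture for plane curves}, arXiv:2608.26087.

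\bibitem[Wa]{Wa} U. Walther, \emph{The Jacobian module, the Milnor fiber, and the $D$-module generated by $f^s$}, Invent. Math. 207 (2017).

\bibitem[Wu]{Wu} L. Wu, \emph{The strong monodromy conjecture for hyperplane arrangements}, arXiv:2605.25335.

\end{thebibliography}

\end{document}
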